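# Unsolvable problems in link cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every connected oriented surface in $S^4$ is slice. Can one tell which surface links are slice? We prove that no algorithm does so, and that no algorithm decides whether two surface links are concordant. This holds even for 2-component links in which one component is an unknotted sphere. For each $n\ge2$, concordance is also undecidable for 2-component links of $n$-spheres in a fixed simply connected $(n+2)$-manifold. Finally, no algorithm decides whether a classical link is slice in Fox's ordinary sense, that is, whether it is a cross-section of a locally flat 2-knot.

## 1. Definitions

Manifolds are oriented. They are smooth unless we say *topological*, and topological submanifolds are locally flat.

An *$n$-link in* a closed $(n+2)$-manifold $X$ is an ordered disjoint union of embedded $n$-spheres. If $X$ is not mentioned, it is $S^{n+2}$. A *surface link* is an ordered disjoint union of closed connected surfaces in $S^4$. The *group* of a link is the fundamental group of its exterior.

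Links $L_0,L_1\subset X$ are *concordant* if some proper embedding of $L_0\times[0,1]$ in $X\times[0,1]$ has ends $L_0$ and $L_1$.

A surface link is *slice* if its components bound disjoint, properly embedded 3-dimensional handlebodies in $B^5$. For a 2-link these handlebodies are the usual slice discs. A surface link concordant to a slice one is slice.

A 1-link $L\subset S^3$ is a *cross-section* of a 2-link $S\subset S^4$ if $S$ meets the equator $S^3$ transversely in $L$. Following Fox [3], a cross-section of a 2-knot is called *slice in the ordinary sense*.

Links are given to algorithms by diagrams or by triangulations. Let $A$ be the set of numbers of the programs which stop with output $0$, and $B$ the set of those which stop with output $1$. These sets are *recursively inseparable*: no recursive set contains $A$ and is disjoint from $B$.

We write $[x,y]=xyx^{-1}y^{-1}$.

## 2. Open problems

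Ogasa [1] lists the following among the basic problems of the subject.

**Problem 2.1.** Given two $n$-links, determine whether they are concordant.

**Problem 2.2.** Determine whether all 2-links are slice.

The next problem goes back to Fox [3, Problem 26], who asked for necessary conditions.

**Problem 2.3.** Determine which 1-links are slice in the ordinary sense.

For one component in dimension four the picture is complete. Kervaire [4] proved that 2-knots are slice. Sunukjian [5] proved that connected surfaces in a simply connected 4-manifold are classified up to concordance by genus and homology class.

For a 2-component 2-link, Ogasa [1] found slice discs whose intersection is a trivial knot in each disc. Surface links have nontrivial concordance invariants, such as the Sato–Levine invariant [6] and Milnor invariants [7]. Miller and Stees [8] recently constructed infinitely many non-concordant 2-component 2-links in $S^2\times S^2$ with null-homologous components. For Problem 2.3, Ogasa [2] showed that the Arf invariant must be defined and vanish.

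Unsolvable problems are known for the isotopy types and the groups of higher-dimensional knots [9], [10]. The group of a link is not a concordance invariant, so those results do not apply to concordance.

## 3. Our problems

We ask whether a list of computable invariants can ever be complete.

**Problem 3.1.** Is there an algorithm which decides whether a surface link is slice? Is there one which decides whether two surface links are concordant?

**Problem 3.2.** Fix a simply connected closed $(n+2)$-manifold $X$. Is there an algorithm which decides whether two $n$-links in $X$ are concordant?

**Problem 3.3.** Is there an algorithm which decides whether a 1-link is slice in the ordinary sense?

Each component of a surface link bounds a handlebody in $B^5$. So the first question asks whether the intersections of these handlebodies can be removed. It is Problem 3.1 of [1] with no restriction on the genus.

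## 4. Main results

**Theorem 4.1.** *There are an integer $g$, a slice surface link $L_*$, and a computable sequence of surface links $L_e=(K,\Sigma_e)$ with the following properties. The component $K$ is an unknotted sphere and $\Sigma_e$ has genus $g$.*

1. *If $e\in A$, then $L_e$ is smoothly isotopic to $L_*$.*
2. *If $e\in B$, then $L_e$ is not slice, even topologically.*

Since $A$ and $B$ are recursively inseparable, we obtain the answer to Problem 3.1.

**Theorem 4.1.1.** *No algorithm decides whether a 2-component surface link is slice. No algorithm decides whether it is concordant to $L_*$. Both statements hold in the smooth and in the topological category.*

The number of components is the least possible, by [5]. If the components are to be spheres, we can move the genus into the ambient manifold.

**Theorem 4.2.** *There is an integer $k$ with the following property. For every $n\ge2$, the manifold $X=\#^k(S^n\times S^2)$ contains a 2-component $n$-link $L_*$ and a computable sequence of 2-component $n$-links $L_e$, all with null-homologous components, such that:*

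1. *if $e\in A$, then $L_e$ is smoothly isotopic to $L_*$;*
2. *if $e\in B$, then $L_e$ is not concordant to $L_*$, even topologically.*

*In particular the answer to Problem 3.2 is negative for this $X$.*

Classical links need a different method, because their isotopy problem is solvable.

**Theorem 4.3.** *There are an integer $m$ and a computable sequence of $m$-component 1-links $L_e$ such that:*

1. *if $e\in A$, then $L_e$ is a cross-section of a topologically unknotted 2-sphere;*
2. *if $e\in B$, then $L_e$ is not a cross-section of any topological 2-link.*

**Theorem 4.3.1.** *In the topological category, no algorithm decides whether a 1-link is slice in the ordinary sense. No algorithm decides whether it is a cross-section of the trivial 2-knot.*

**Note.** We do not settle Problems 2.1 and 2.2 for spheres in $S^{n+2}$. Theorem 4.3(1) uses Freedman's theory, and we do not settle Problem 3.3 in the smooth category.

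## 5. Two lemmas on groups

Lemma 1 is a form of the inseparability theorems of Gurevich for semigroups [11] and of Kharlampovich for finite nilpotent groups [12]. We prove the exact statement that we need.

For a group $P$, the wreath product $P\wr\mathbb Z/d$ is generated by the functions $f:\mathbb Z/d\to P$ and an element $t$ of order $d$, with $(tft^{-1})(j)=f(j+1)$.

**Lemma 1.** *There are a finitely presented group*
$$G=\langle x_1,\dots,x_a\mid [x_{i(j)},v_j],\ j=1,\dots,b\rangle$$
*and a computable sequence of words $u_e$ with the following properties.*

1. *Every $v_j$ and every $u_e$ has total exponent sum zero.*
2. *If $e\in A$, then $u_e=1$ in $G$.*
3. *If $e\in B$, then some homomorphism $\psi$ from $G$ to a finite 2-group satisfies $\psi([x_1,u_e])\ne1$. In particular $\psi(u_e)\neq1$.*

**Proof of Lemma 1.** We construct a ring, then a group $Q$, and then $G$.

Take a deterministic Turing machine with terminal states $q_A$ and $q_B$. On input $e$ it is to stop in $q_A$ if $e\in A$, and in $q_B$ if $e\in B$. Use Post's encoding. A configuration is a word $h\sigma q\tau h$, where $h$ is an end marker, $q$ is a state, $\sigma$ and $\tau$ are tape words, and $\tau$ is nonempty. With $s_0$ the blank, the instructions become finitely many rules of the forms
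$$qs\to q's',\quad qss'\to sq's',\quad qsh\to sq's_0h,\quad s'qs\to q's's,\quad hqs\to hq's_0s .$$
A rule, applied in either direction, takes configurations to configurations. At most one rule applies forwards to a given configuration, and it does not shorten it. Let $c_e$ be the initial configuration for input $e$.

Let $R$ be the quotient of the free unital $\mathbb F_2$-algebra on all these letters by the rules, read as equations, and by $q_A=0$. Let $\mathfrak m$ be the ideal generated by the letters, so that $R/\mathfrak m=\mathbb F_2$. If $e\in A$, then $c_e=0$ in $R$.

Let $e\in B$. Let $c'$ be the terminal configuration and $l$ its length. Let $\mathcal C$ be the set of configurations from which the machine reaches $c'$. By determinism, $\mathcal C$ is closed under the rules in both directions. Its members have length at most $l$ and do not contain $q_A$. Consider the linear functional on the free algebra which is $1$ on $\mathcal C$ and $0$ on all other words. It descends to $R/\mathfrak m^{l+1}$. Hence $c_e\ne0$ in this finite ring.

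Krstić and McCool [13] proved that the Steinberg group $St_r(R)$ of a finitely presented ring is finitely presented for $r\ge4$. Let $Q$ be the kernel of $St_5(R)\to GL_5(R/\mathfrak m)$. It has finite index, so it is finitely presented.

Let $w_e\in Q$ be the Steinberg generator $x_{12}(c_e)$. The Steinberg commutator relations and Reidemeister–Schreier rewriting compute a word for $w_e$. If $e\in A$, then $w_e=1$. If $e\in B$, then $w_e$ has nontrivial image $w$ in the finite 2-group $P_0=1+M_5(\mathfrak m/\mathfrak m^{l+1})$.

Write $Q=\langle x_2,\dots,x_a\mid r_1,r_2,\dots\rangle$. Add a generator $x_1$ and put
$$G=\langle x_1,\dots,x_a\mid [x_i,r_j]\text{ for all }i,j\rangle,\qquad u_e=[x_1,w_e].$$
Since $[x_i,r]=[x_i,rx_i^{p}]$ for every $p$, we can arrange (1). If $w_e=1$ in $Q$, then $w_e$ is central in $G$. This gives (2).

For (3), map $G$ to $P_0\wr\mathbb Z/4$. Send $x_1$ to $t$, and send the other generators through $Q\to P_0$ to functions supported at $0$. The image of $[x_1,[x_1,w_e]]$ has the value $w\ne1$ at $-2$. ∎

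Lemma 2 will reduce the number of components to two. Its idea comes from the wreath product embeddings of B. H. and H. Neumann [14].

Put $s_i=2^i-2$. Let $\Gamma$ be a group with elements $z_1,\dots,z_r$ which form a basis of $H_1(\Gamma)\cong\mathbb Z^r$. Put
$$\Gamma^*=\langle\,\Gamma,t\mid z_1=t^{-s_i}z_it^{s_i},\ i=2,\dots,r\,\rangle,\qquad d=2^{r+1}.$$

**Lemma 2.** *For every homomorphism $\psi:\Gamma\to P$ there is a homomorphism $\Psi:\Gamma^*\to P\wr\mathbb Z/d$ with the following properties.*

1. *$\Psi(t)=t$, and for $\gamma\in\Gamma$ the element $\Psi(\gamma)$ is a function with $\Psi(\gamma)(0)=\psi(\gamma)$.*
2. *If $\psi(z_1)=1$, then $\Psi(t^{-s_i}\gamma t^{s_i})(0)=1$ for all $\gamma\in\Gamma$ and $i\ge2$.*

**Proof of Lemma 2.** Put $f(s_i)=\psi(z_i)$, and $f=1$ elsewhere on $\mathbb Z/d$. The differences $s_i-s_{i'}$ with $i\ne i'$ are distinct and nonzero modulo $d$. So for $j\ne0$, at most one of the residues $j+s_i$ lies in $\{s_1,\dots,s_r\}$.

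Hence for $j\neq0$ there is a homomorphism $\psi_j:\Gamma\to H_1(\Gamma)\to P$ with $\psi_j(z_i)=f(j+s_i)$. Put $\psi_0=\psi$ and $\Psi(\gamma)(j)=\psi_j(\gamma)$. Then $\Psi(z_i)=t^{s_i}ft^{-s_i}$, so the new relations hold. This proves (1).

The value in (2) is $\psi_{-s_i}(\gamma)$. The image of $\psi_{-s_i}$ is generated by $f(0)=\psi(z_1)$. ∎

## 6. Proof of Theorem 4.1

We use three standard facts. The first two concern a *tube*, that is, an orientation-compatible surgery on a codimension two submanifold along an arc, in ambient dimension at least four (see [15]).

**(T1)** Suppose the arc joins components with based meridians $x$ and $x'$, and represents $v$ when closed up by the base paths. Then the tube changes the group by adding the relation $x=vx'v^{-1}$.

**(T2)** Arcs in the exterior which are homotopic rel ends are isotopic, and their tubes give isotopic submanifolds.

**(S)** (Stallings [16].) Suppose a map $E\to V$ of connected spaces is bijective on $H_1$ and surjective on $H_2$. Then every homomorphism from $\pi_1E$ to a nilpotent group factors uniquely through $\pi_1V$.

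Locally flat submanifolds of codimension two have normal bundles ([17], [18, §9.3]). So the obstructions below apply in both categories.

**The construction.** Take a 4-ball $B_0\subset S^4$ containing the base point and a trivial link of $a$ spheres, with meridians $x_1,\dots,x_a$. For each $j$, attach a tube along $v_j$ from the $i(j)$-th sphere to itself. The resulting surface link $\mathcal R$ has group $G$.

Let $c_*$ be a round circle in a small ball near the base point. Let $c_e\subset B_0-\mathcal R$ be a circle which represents $u_e$ and shares a fixed arc $I_0$ with $c_*$.

A circle in $S^4$ has two classes of normal framings, distinguished by the spin structure. Give $c_e$ and $c_*$ the framing of $S^1\times D^3\subset\partial(D^2\times D^3)=S^4$. Let their tubular neighborhoods agree over $I_0$.

In the tubular neighborhood $S^1\times D^3$ of $c_e$, put the tori
$$T_1\cup T_2=S^1\times(\text{Hopf link}),$$
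with meridians $z_1,z_2$. By van Kampen's theorem, the group of $T_1\cup T_2\cup\mathcal R$ is
$$\Gamma=\langle\,G,z_1,z_2\mid [z_1,z_2],\ [z_1,u_e],\ [z_2,u_e]\,\rangle .$$
Call the components of $\mathcal R$ by the names $T_3,\dots,T_r$, where $r=a+2$, and put $z_{i+2}=x_i$.

Let $K$ be an unknotted sphere in a ball disjoint from $B_0$, with meridian $t$. For each $i\ge2$, join $T_1$ to $T_i$ by a tube along $t^{-s_i}$. These tubes meet $T_1\cup T_2$ over $I_0$. We choose their cores independently of $e$, and choose $c_e$ to avoid them.

The result is a connected surface $\Sigma_e$ of genus $g=b+2$. Put $L_e=(K,\Sigma_e)$. Its group is $\Gamma^*$ by (T1). The construction is effective in the word $u_e$. Define $L_*$ in the same way from $c_*$.

**Claim.** *$L_*$ is slice.*

*Proof.* The two tori around $c_*$ bound the disjoint solid tori $D^2\times(\text{Hopf link})$ in $D^2\times D^3=B^5$. The link $L_*$ is obtained by attaching tubes to the split union of these tori and a trivial 2-link. Each tube adds a 1-handle to the handlebodies, inside a collar of $S^4$. ∎

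**Proof of (1).** Let $e\in A$. Then $u_e=1$ in $G$, so $c_e$ is isotopic to $c_*$ rel $I_0$ in $B_0-\mathcal R$. By general position the moving arc misses the cores of the last tubes. The isotopy matches the framings, since both were selected by the spin structure of $S^4$. Hence it carries $L_e$ to $L_*$.

**Proof of (2).** Let $e\in B$, and take $\psi:G\to P$ from Lemma 1. Extend it to $\Gamma\to P\times\mathbb Z/2$ by sending $z_1$ to $1$ and $z_2$ to the generator of $\mathbb Z/2$. Lemma 2 gives a homomorphism $\Psi$ from $\Gamma^*$ to a finite 2-group.

Let $\Sigma_e\times S^1$ be the boundary of a tubular neighborhood of $\Sigma_e$. Its fundamental group is generated by the meridian $z_1$ and by push-offs of loops in the punctured surfaces $T_i$. In $\Gamma^*$ such a push-off has the form $t^{-s_i}\gamma t^{s_i}$ with $\gamma\in\Gamma$. So $\Psi$ maps $\pi_1(\Sigma_e\times S^1)$ into the group of functions.

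Evaluate these functions at $0$. The meridian dies, and we obtain
$$\chi:\pi_1\Sigma_e\to P\times\mathbb Z/2 .$$
By Lemma 2(2), $\chi$ is trivial on the punctured $T_i$ for $i\ge2$. So it factors through the degree one map $\Sigma_e\to T_1$. The two circle factors of $T_1$ push off to $u_e$ and $z_2^{\pm1}$. Thus the image of $\chi$ is $\langle\psi(u_e)\rangle\times\mathbb Z/2$.

The first factor is a nontrivial cyclic 2-group. Projecting each factor onto $\mathbb Z/2$ gives classes $\theta_1,\theta_2\in H^1(\Sigma_e;\mathbb F_2)$. They are pulled back from a basis of $H^1(T_1;\mathbb F_2)$. Therefore
$$\langle\theta_1\cup\theta_2,[\Sigma_e]\rangle=1. \tag{$*$}$$

Suppose that $K$ and $\Sigma_e$ bound disjoint handlebodies $D$ and $H$ in $B^5$. Let $E$ be the exterior of $L_e$ and $V$ that of $D\cup H$. For $p=1,2$, the exact sequences of the pairs and the Thom isomorphism identify $H_p(E)\to H_p(V)$ with
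$$H_{p-1}(K\cup\Sigma_e)\to H_{p-1}(D\cup H).$$
This map is bijective for $p=1$ and surjective for $p=2$. By (S), $\Psi$ extends over $\pi_1V$.

The map $\pi_1(\Sigma_e\times S^1)\to\pi_1V$ factors through the surjection onto $\pi_1(H\times S^1)$. Hence $\chi$ factors through the surjection $\pi_1\Sigma_e\to\pi_1H$. So $\theta_1$ and $\theta_2$ extend over $H$. This contradicts $(*)$, because $\Sigma_e=\partial H$. Theorem 4.1 is proved. ∎

## 7. Proof of Theorem 4.2

Apply the construction before Lemma 2 to $\Gamma=G$ and $z_i=x_i$. Write $x=x_1$. After conjugating the relators we have
$$G^*=\langle\,x,t\mid [x,\bar v_j],\ j=1,\dots,b\,\rangle,\qquad \bar v_j=t^{-s_{i(j)}}v_j\,t^{s_{i(j)}} .$$

Put $k=b+1$. In the $j$-th summand of $X$ take two parallel copies $S_j,S'_j$ of $S^n\times\{\text{point}\}$, with opposite orientations. Their complement in $S^n\times S^2$ has infinite cyclic group, generated by a common meridian $y_j$. Add a trivial link $(K_1,K_2)$ in a ball, with meridians $t$ and $x$. The group of the union of all these spheres is free on $t,x,y_1,\dots,y_k$.

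Tube $K_2$ to every $S_j$ along the trivial word. For $j\le b$, tube it to $S'_j$ along $\bar v_j$. By (T1) the group is now $G^*$.

One sphere $S'_k$ remains. Tube $K_2$ to it along $u_e$ to obtain $L_e$, or along the trivial word to obtain $L_*$. Both are 2-component $n$-links with null-homologous components. Their groups are $G^*/\langle\langle[x,u_e]\rangle\rangle$ and $G^*$.

If $e\in A$, the two last arcs are homotopic, and (T2) gives (1).

Let $e\in B$. By Lemmas 1 and 2, some homomorphism from $G^*$ to a finite 2-group $P'$ does not kill $[x,u_e]$. So the group of $L_e$ has strictly fewer homomorphisms to $P'$ than the group of $L_*$.

On the other hand, the exterior of a concordance is a homology cobordism between the link exteriors, by the Mayer–Vietoris sequence. By (S), the groups of concordant links have equally many homomorphisms to $P'$. This gives (2). ∎

## 8. Proof of Theorem 4.3

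In this section 4-manifolds are topological.

We shall cut a 2-knot by $S^3$ so that one half has group $G*(\text{free group})$. We then tie knots into the cross-section along certain curves. When these curves are null-homotopic in both halves, the new link is still a cross-section. In the other direction, signatures force the curves to die in the finite 2-quotients of both halves of any 2-link with that cross-section. This will let us recover the finite 2-quotients of $G$.

Let $\eta=\bigcup\eta_i$ be a framed link in a 3-manifold $N$, and let $J$ be a knot. The *infection* $N(\eta;J)$ is obtained by replacing each $\eta_i\times D^2$ by the exterior of $J$. The meridian of $J$ is glued to the framing curve of $\eta_i$, which we still call $\eta_i$. The longitude of $J$ is glued to the meridian of $\eta_i$.

There is a *collapse* $\pi_1N(\eta;J)\to\pi_1N$. It is surjective, and its kernel is normally generated by the commutator subgroups of the inserted knot groups. A nilpotent quotient of a knot group is cyclic. So every homomorphism from $\pi_1N(\eta;J)$ to a finite 2-group factors through the collapse.

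From now on $J$ is the connected sum of $\nu$ copies of one trefoil, with $\nu$ even. Thus $\mathrm{Arf}(J)=0$.

Lemma 3 is the argument of Cochran, Friedl and Teichner [19], applied to an arbitrary 4-manifold.

**Lemma 3.** *Let $X$ be a compact connected 4-manifold with connected boundary $N$. Suppose that each $\eta_i$ is null-homotopic in $X$. Then $N(\eta;J)$ bounds a 4-manifold $X'$ with $\chi(X')=\chi(X)$ and $\pi_1X'\cong\pi_1X$. Under this isomorphism, the map $\pi_1N(\eta;J)\to\pi_1X'$ is the collapse followed by $\pi_1N\to\pi_1X$.*

**Proof of Lemma 3.** Let $M_J$ be the 0-surgery on $J$. Its class in $\Omega_3^{\rm spin}(S^1)\cong\mathbb Z/2$ is $\mathrm{Arf}(J)=0$. After surgery on circles, $M_J$ bounds a spin 4-manifold $Z$ whose group $\pi_1Z\cong\mathbb Z$ is generated by the meridian.

Since $H_1(M_J)\cong H_1(Z)$, the intersection form of $Z$ is unimodular and $\chi(Z)=b_2(Z)$. Adding copies of the $\pm E_8$ manifold, we make the signature zero. The form is then a sum of hyperbolic planes. Every class in $H_2(Z)$ is spherical, because $H_2(\mathbb Z)=0$.

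Glue a copy of $Z$ to $X$ for each $i$, identifying the surgery solid torus of $M_J$ with $\eta_i\times D^2$. The result $X_1$ has boundary $N(\eta;J)$. It has the required fundamental group and the required boundary homomorphism.

Represent a hyperbolic basis of each $H_2(Z)$ by framed immersed spheres in that copy of $Z$. Each map $\pi_1Z\to\pi_1X_1$ is trivial. Hence the union of the spheres is $\pi_1$-null in $X_1$, and their intersection numbers over $\mathbb Z[\pi_1X_1]$ are the integral ones.

We now use [18, Theorem 6.1]: a $\pi_1$-null immersion of a union of transverse pairs of spheres, with algebraically trivial intersections, is $s$-cobordant rel boundary to an embedding. This theorem has no hypothesis on the fundamental group.

So $X_1$ is $s$-cobordant rel boundary to a manifold in which the pairs are disjointly embedded. Each pair has a punctured $S^2\times S^2$ as a neighborhood. Replace these neighborhoods by 4-balls to obtain $X'$. ∎

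Lemma 4 uses the Cheeger–Gromov bound in the way introduced by Cochran and Teichner [20].

**Lemma 4.** *For every closed connected 3-manifold $N$ there is a constant $C(N)$, independent of $\eta$, with the following property. Suppose that $N(\eta;J)=\pm\partial U$ for a compact connected 4-manifold $U$, and that*
$$\nu>C(N)+2\dim H_2(U;\mathbb F_2).$$
*Then every homomorphism $\phi$ from $\pi_1U$ to a finite 2-group $P$ kills every $\eta_i$.*

**Proof of Lemma 4.** We use two properties of the invariant $\rho(N,\phi)$ of a 3-manifold with a homomorphism to $P$ (see [21], [22]).

- If $W$ is a compact 4-manifold with a $P$-covering $\widetilde W$, then $\rho(\partial W)=\mathrm{sign}(\widetilde W)/|P|-\mathrm{sign}(W)$.
- There is a constant $C(N)$ with $|\rho(N,\phi)|\le C(N)$ for all $P$ and $\phi$.

The module $\mathbb F_2[P]$ has a composition series with $|P|$ trivial factors. So $\dim H_2(\widetilde U;\mathbb F_2)\le|P|\dim H_2(U;\mathbb F_2)$. It follows that
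$$|\rho(N(\eta;J),\phi)|\le2\dim H_2(U;\mathbb F_2).$$

The restriction of $\phi$ to the boundary factors through $\pi_1N$. Glue copies of $Z$ to one end of $N\times[0,1]$ as in Lemma 3. We obtain a cobordism $W$ over $P$ from $N$ to $N(\eta;J)$.

Let $d_i$ be the order of $\phi(\eta_i)$. Over the $i$-th copy of $Z$ lie $|P|/d_i$ copies of its $d_i$-fold cyclic covering $Z_{d_i}$. Each is attached along one solid torus, whose core has infinite order in $H_1(Z_{d_i})$. By the Mayer–Vietoris sequence the signatures add. Hence
$$\rho(N(\eta;J),\phi)-\rho(N,\phi)=\sum_i\Big(\frac{\mathrm{sign}Z_{d_i}}{d_i}-\mathrm{sign}Z\Big)=\pm\sum_i\frac1{d_i}\sum_{\omega^{d_i}=1}\sigma_J(\omega).$$
Here $\sigma_J$ is the Levine–Tristram signature, and the last equality is the usual formula for cyclic coverings [23].

The values of $\sigma_J$ are all $\geq0$ or all $\leq0$, and $|\sigma_J(\omega)|=2\nu$ when $\mathrm{Re}\,\omega\le0$. If $d_i>1$, at least half of the $d_i$-th roots of unity satisfy $\mathrm{Re}\,\omega\le0$. The right side would then have absolute value at least $\nu$, against the hypothesis. So every $d_i$ is $1$. ∎

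In the rest of this section, homology and cohomology have coefficients $\mathbb F_2$. We write $\hat\pi$ for the pro-2 completion of $\pi$. We need three standard facts on finitely generated pro-2 groups [24].

**(P1)** For a space $W$ with group $\pi$, the map $H^p(\hat\pi)\to H^p(W)$ is bijective for $p=1$ and injective for $p=2$.

**(P2)** Elements which form a basis of $H_1$ generate the group, and the least number of relations on them is $\dim H^2$. Every presentation has at least $\dim H^2$ relations.

**(P3)** A homomorphism which is bijective on $H^1$ and injective on $H^2$ is an isomorphism.

**Lemma 5.** *Let $\mathcal G$ be a finitely generated pro-2 group with $\dim H^2(\mathcal G)\le c$. Suppose that $y\in\mathcal G$ commutes with elements $g_1,\dots,g_k$ which are independent in $H_1(\mathcal G)$. If $k>2c+2$, then $y=1$.*

**Proof of Lemma 5.** Extend the $g_i$ to a basis $g_1,\dots,g_d$ of $H_1(\mathcal G)$. Suppose that $y$ survives in a finite quotient $P$, and put $M=\mathbb F_2[P]$.

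By (P2), continuous crossed homomorphisms $\delta:\mathcal G\to M$ correspond to the tuples $(\delta g_i)\in M^d$ which satisfy $c$ linear equations with values in $M$. So those with $\delta y=0$ form a space of dimension at least $(d-c-1)|P|$.

For such a $\delta$ and for $i\le k$, the equation $\delta(yg_i)=\delta(g_iy)$ says that $y$ fixes $\delta g_i$. The fixed space of $y$ in $M$ has dimension at most $|P|/2$. Hence $d-c-1\le d-k/2$, that is, $k\le2c+2$. ∎

**Lemma 6.** *There is a 2-knot $S$ with group $\mathbb Z$, cut by $S^3$ into ribbon surfaces $F_\pm\subset B^4_\pm$, with the following properties. Let $L$ be the cross-section. Let $E$, $X$ and $Y$ be the exteriors of $L$, $F_+$ and $F_-$.*

1. *$\pi_1X$ is the free product of $G$ and a free group, and the $x_i$ are meridians.*
2. *For some $c$, the group $\pi_1E$ has a presentation with $c$ relators, and each of $F_\pm$ has at least $4c+6$ components.*

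**Proof of Lemma 6.** Take a disc $D\subset S^3$ with $b$ short untwisted bands $\beta_j$ attached along disjoint intervals of $\partial D$. The boundary of this planar surface is a trivial link. Choose $a-1$ disjoint proper arcs which cut $D$ into discs $D_1,\dots,D_a$, with $\beta_j$ attached to $D_{i(j)}$.

The complement of $\partial D$ and the arcs has free fundamental group on the loops $x_i$ dual to the $D_i$. The meridians of the arcs normally generate the subgroup of words of total exponent sum zero. So finger moves of the bands across the arcs can make $\beta_j$ read the word $v_j$. These moves are isotopies of the bands in the complement of $\partial D$.

Now remove a thin strip of $D$ along each arc. The discs $D_i$ and the bands $\beta_j$ define a ribbon surface $F_+$, whose exterior has group $G$.

Restoring the strips is a sequence of band moves from $\partial F_+$ to a trivial link. These bands, followed by discs capping that link, form a ribbon surface $F_-$. The union $S=F_+\cup F_-$ is a sphere. Its group is $G/(x_1=\dots=x_a)=\mathbb Z$.

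Let $c$ be the number of relators in a presentation of the group of the present cross-section. Push a small disc of $F_-$ across $S^3$. The cross-section gains a split unknot, $F_+$ gains a separate trivial disc, and $F_-$ gains a trivial band. The groups of $E$ and $X$ gain a free generator and no relator. Do this $4c+5$ times, and then $4c+5$ times with the two sides exchanged. ∎

**The construction.** Put $\pi=\pi_1E$, and let $m$ be the number of components of $L$. Since $F_\pm$ are ribbon surfaces, $\pi$ maps onto $\pi_1X$ and onto $\pi_1Y$. Let $K_X$ and $K_Y$ be the kernels. By van Kampen's theorem,
$$\pi/K_XK_Y\cong\mathbb Z, \tag{$**$}$$
where the isomorphism is the total linking number with $L$.

Choose finite sets $\{\zeta_j\}$ and $\{\xi_i\}$ which normally generate $K_X$ and $K_Y$ respectively. By $(**)$ and Lemma 1(1), there is an element $\tilde u_e\in K_Y$ which maps to $u_e\in\pi_1X$. Both conditions are recursively enumerable, so a word for $\tilde u_e$ can be computed.

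Represent the elements
$$\tilde u_e\quad\text{and}\quad[\xi_i,\zeta_j]\ \ (\text{all }i,j)$$
by the components of a link $\eta\subset E$. By crossing changes of $\eta$ with itself, make it a trivial link in $S^3$. Give it the 0-framing.

Infection along $\eta$ gives $S^3$ again. It changes $L$ into a link $L_e$ with exterior $E_e=E(\eta;J)$. To draw $L_e$, take disjoint discs spanning $\eta$, and tie the strands through each disc into the knot $J$.

It remains to choose $\nu$. Orient $L$ in any way and partition its components in any way. Let $F$ be a union of planar surfaces, one for each block, with boundary circles indexed by that block. Form $E\cup(F\times S^1)$, gluing the circle fibers to meridians, and $\partial F$ to the parallels whose total linking number with $L$ is zero.

This gives a finite list of closed 3-manifolds $N$. Fix an even $\nu$ which exceeds $C(N)+2m$ for all of them. The number $\nu$ does not depend on $e$, so the sequence $L_e$ is computable.

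**Proof of (1).** Let $e\in A$. Then every component of $\eta$ lies in $K_X\cap K_Y$. Apply Lemma 3 to $X$ and to $Y$, obtaining $X'$ and $Y'$. Glue back $F_+\times D^2$ and $F_-\times D^2$.

Each of the two resulting manifolds is simply connected, has Euler characteristic $1$, and has boundary $S^3$. By Freedman's theorem each is a 4-ball. So $L_e$ is a cross-section of a topological 2-knot in $S^4$.

The collapse is surjective, so by $(**)$ this 2-knot has group $\mathbb Z$. It is therefore topologically unknotted [18, Theorem 11.7A].

**Proof of (2).** Suppose that $L_e$ is a cross-section of a topological 2-link. Discard the components which miss $S^3$. Let $U$ and $V$ be the exteriors of the two halves. We show that $u_e$ dies in every finite 2-quotient of $G$, so that $e\notin B$.

The collapse identifies $\widehat{\pi_1E_e}$ with $\hat\pi$. So the inclusions induce homomorphisms
$$\alpha:\hat\pi\to\widehat{\pi_1U},\qquad\beta:\hat\pi\to\widehat{\pi_1V}.$$
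The groups $H_1(U)$ and $H_1(V)$ are generated by meridians, so $\alpha_*$ and $\beta_*$ are onto on $H_1$.

By Alexander duality $H_2(U\cup V)=0$. The Mayer–Vietoris sequence then shows:

- (a) the map $(\alpha_*,\beta_*):H_1(E_e)\to H_1(U)\oplus H_1(V)$ is injective;
- (b) the groups $H^2(U)$ and $H^2(V)$ inject into $H^2(E_e)$, which has dimension $m-1$.

By (b) and (P1), $\alpha^*$ and $\beta^*$ are injective on $H^2$. By (P2), $\dim H^2(\hat\pi)\le c$. Hence Lemma 5 applies to both $\widehat{\pi_1U}$ and $\widehat{\pi_1V}$.

**Claim.** *Both $\alpha$ and $\beta$ kill $\tilde u_e$ and all the $[\xi_i,\zeta_j]$.*

*Proof.* Each half of the 2-link is a union of planar surfaces. Trivialize the normal bundles of the spheres. A curve on a pushed-off sphere has linking number zero with the 2-link. Hence, up to orientation, each of $\partial U$ and $\partial V$ is $N(\eta;J)$ for some $N$ in our finite list. By (b) and the choice of $\nu$, Lemma 4 applies. ∎

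Let $H_\xi$ and $H_\zeta$ be the subspaces of $H_1(E)$ spanned by the $\xi_i$ and by the $\zeta_j$. They are the kernels of the maps to $H_1(Y)$ and to $H_1(X)$.

Statement (a) for the 2-knot $S$ gives $H_\xi\cap H_\zeta=0$. By $(**)$, the sum $H_\xi\oplus H_\zeta$ is the hyperplane on which the total linking number is even. Thus $\dim H_\xi=\dim H_1(X)-1$ and $\dim H_\zeta=\dim H_1(Y)-1$. By Lemma 6(2), both dimensions are at least $4c+5$.

By (a), one of $\alpha_*H_\xi$ and $\beta_*H_\xi$ has dimension greater than $2c+2$. Exchanging the names of $U$ and $V$, we may assume it is the first. Each $\alpha(\zeta_j)$ commutes with all the $\alpha(\xi_i)$. So Lemma 5 gives
$$\alpha(\zeta_j)=1\quad\text{for all }j.$$

Now (a) shows that $\beta_*$ is injective on $H_\zeta$. A second use of Lemma 5 gives $\beta(\xi_i)=1$ for all $i$. By (a) again, $\alpha_*$ is injective on $H_\xi$.

Since $\alpha$ kills the $\zeta_j$, it factors through a homomorphism
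$$\gamma:\widehat{\pi_1X}\to\widehat{\pi_1U}.$$
The total linking number modulo 2 extends over $U$, so $\ker\alpha_*\subset H_\xi\oplus H_\zeta$. It follows that $\ker\alpha_*=H_\zeta$. Hence $\gamma$ is bijective on $H_1$, and so on $H^1$. It is injective on $H^2$, because $\alpha^*$ is. By (P3), $\gamma$ is an isomorphism.

By the Claim, $\gamma(u_e)=\alpha(\tilde u_e)=1$. So $u_e=1$ in $\widehat{\pi_1X}$. Since $G$ is a retract of $\pi_1X$, the element $u_e$ dies in every finite 2-quotient of $G$. By Lemma 1(3), $e\notin B$. Theorem 4.3 is proved. ∎

## 9. Further results

Fox asked for necessary conditions. Our theorems show that computable necessary conditions are never sufficient.

**Theorem 9.1.**

1. *Suppose that a decidable condition holds for all topological cross-sections of the trivial 2-knot. Then it holds for some 1-link which is not a cross-section of any topological 2-link.*
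2. *Suppose that a decidable condition holds for all smoothly slice 2-component surface links. Then it holds for some 2-component surface link which is not topologically slice.*

**Proof.** Take the sequence $L_e$ of Theorem 4.3 in the first case, and that of Theorem 4.1 in the second. The set of $e$ for which $L_e$ satisfies the condition is recursive and contains $A$. So it meets $B$. ∎

## References

[1] E. Ogasa, Link cobordism and the intersection of slice discs, Bull. London Math. Soc. 31 (1999); arXiv:1803.02892.

[2] E. Ogasa, Some properties of ordinary sense slice 1-links: some answers to the problem (26) of Fox, arXiv:1803.04586.

[3] R. H. Fox, Some problems in knot theory, in *Topology of 3-manifolds and related topics*, Prentice-Hall, 1962.

[4] M. Kervaire, Les nœuds de dimensions supérieures, Bull. Soc. Math. France 93 (1965).

[5] N. Sunukjian, Surfaces in 4-manifolds: concordance, isotopy, and surgery, Int. Math. Res. Not. (2015).

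[6] N. Sato, Cobordisms of semi-boundary links, Topology Appl. 18 (1984).

[7] B. Audoux, J.-B. Meilhan and A. Yasuhara, Milnor-type invariants for surface-links and cut-diagrams, preprint, 2021.

[8] M. Miller and R. Stees, Non-concordant 2-links in simply-connected 4-manifolds, arXiv:2610.38979.

[9] A. Nabutovsky and S. Weinberger, Algorithmic unsolvability of the triviality problem for multidimensional knots, Comment. Math. Helv. 71 (1996).

[10] F. González-Acuña, C. McA. Gordon and J. Simon, Unsolvable problems about higher-dimensional knots and related groups, Enseign. Math. 56 (2010).

[11] Yu. Gurevich, The word problem for certain classes of semigroups, Algebra i Logika 5 (1966).

[12] O. Kharlampovich, The universal theory of the class of finite nilpotent groups is undecidable, Mat. Zametki 33 (1983).

[13] S. Krstić and J. McCool, Presenting $GL_n(k\langle T\rangle)$, J. Pure Appl. Algebra 141 (1999).

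[14] B. H. Neumann and H. Neumann, Embedding theorems for groups, J. London Math. Soc. 34 (1959).

[15] J. Boyle, Classifying 1-handles attached to knotted surfaces, Trans. Amer. Math. Soc. 306 (1988).

[16] J. Stallings, Homology and central series of groups, J. Algebra 2 (1965).

[17] R. Kirby and L. Siebenmann, Normal bundles for codimension 2 locally flat imbeddings, Lecture Notes in Math. 438, Springer, 1975.

[18] M. Freedman and F. Quinn, *Topology of 4-manifolds*, Princeton University Press, 1990.

[19] T. Cochran, S. Friedl and P. Teichner, New constructions of slice links, Comment. Math. Helv. 84 (2009); arXiv:0709.2148.

[20] T. Cochran and P. Teichner, Knot concordance and von Neumann $\rho$-invariants, Duke Math. J. 137 (2007).

[21] J. Cheeger and M. Gromov, Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss–Bonnet theorem for open manifolds, J. Differential Geom. 21 (1985).

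[22] J. C. Cha, A topological approach to Cheeger–Gromov universal bounds for von Neumann $\rho$-invariants, Comm. Pure Appl. Math. 69 (2016).

[23] A. Casson and C. McA. Gordon, On slice knots in dimension three, Proc. Sympos. Pure Math. 32 (1978).

[24] J. Neukirch, A. Schmidt and K. Wingberg, *Cohomology of number fields*, Springer, §§1.6 and 3.9; J.-P. Serre, *Galois cohomology*, Springer, Chapter I, §§2.6 and 4.
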